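\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbb I}

\title{\bf The Optimal Rate of Convergence to the Kesten--McKay Law for the Expected Spectrum of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mathbf A$ be the adjacency matrix of a uniformly chosen simple $d$-regular graph on $n$ vertices, with $d\ge3$ fixed. We prove that the expected spectral distribution function of $\mathbf A$ lies within $C/n$ of the Kesten--McKay distribution function on the whole real line, including the spectral edges. This order is optimal, and it improves the bound $n^{-1+\varepsilon}$ given by eigenvalue rigidity. In particular, the expected number of eigenvalues violating the Ramanujan bound stays bounded. The proof combines a switching identity for the non-backtracking resolvent with an induction that carries a local law down to a constant multiple of $1/n$.
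\end{abstract}

\section{Introduction}

Fix $d\ge3$ and put $q=d-1$, $\rho=2\sqrt q$. For $n>d$ with $nd$ even, let $\mathcal G_n$ be uniformly distributed on the simple $d$-regular graphs with vertices $1,\dots,n$. Its adjacency matrix $\mathbf A$ has eigenvalues $\lambda_1,\dots,\lambda_n$. Set
\[
\mathcal F_n(x)=\frac1n\,\#\{j:\lambda_j\le x\},\qquad F_n(x)=\E\mathcal F_n(x).
\]
Let $F$ be the Kesten--McKay distribution function, whose density on $[-\rho,\rho]$ is $d\sqrt{\rho^2-x^2}/(2\pi(d^2-x^2))$. We study
\[
\Delta_n=\sup_x|F_n(x)-F(x)|.
\]

That $\Delta_n\to0$ goes back to Kesten \cite{Ke} and McKay \cite{Mc}. Estimates on logarithmic scales were given in \cite{DP,Ge}. Local laws on the scale $(\log n)^C/n$ were proved by Bauerschmidt, Huang and Yau \cite{BHY} for large $d$, and by Huang and Yau \cite{HY} for all $d\ge3$. The latter gives $\Delta_n\le n^{-c}$. The rigidity theorem of Huang, McKenzie and Yau \cite{HMY1,HMY2} gives $\Delta_n=O(n^{-1+\varepsilon})$ for each $\varepsilon>0$, which is the best earlier bound we know. Local statistics are now known to be universal at the edge \cite{HMY2} and in the bulk \cite{HHW,OA}. Those theorems describe windows holding boundedly many eigenvalues, and they do not control the error accumulated over a long interval.

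Metz, Parisi and Leuzzi \cite{MPL} computed a correction of order $1/n$ to the mean spectral density by the replica method. Corrections of this order are rigorous for smooth test functions; see \cite{CGTV} for the permutation model. For a sharp cutoff, the rate $1/n$ is known for Wigner matrices, by work of G\"otze and Tikhomirov \cite{GT}. We prove it for regular graphs of every fixed degree.

\begin{thm}\label{main}
For every $d\ge3$ there is a constant $C=C(d)$ such that, for all $n$,
\[
\Delta_n\le Cn^{-1}.
\]
\end{thm}

\begin{cor}\label{cormain}
If $h:\mathbb R\to\mathbb R$ has finite total variation $\|h\|_{TV}$, then
\[
\Big|\E\sum_{j=1}^nh(\lambda_j)-n\int h\,dF\Big|\le C\|h\|_{TV}.
\]
In particular $\E\,\#\{j:|\lambda_j|\ge2\sqrt{d-1}\}\le C$, and each real number has expected multiplicity at most $C$ as an eigenvalue of $\mathbf A$.
\end{cor}

\begin{rem}
Since $d>\rho$ is always an eigenvalue, $\Delta_n\ge1/n$. The theorem fails for $d=2$: there the multiplicity of the eigenvalue $2$ is the number of cycles, whose mean has order $\log n$.
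\end{rem}

Theorem \ref{main} will follow from an estimate for Stieltjes transforms. For $z=u+iv$, $v>0$, we use the sign convention $s_H(z)=\int(z-x)^{-1}dH(x)$. Let $w=w(z)$ be the root of $qw^2-zw+1=0$ with $|w|<q^{-1/2}$. Then $\im w<0$ and $s:=s_F=w/(1-w^2)$. Put
\[
\mathbf R=(z\mathbf I-\mathbf A)^{-1},\qquad m_n=\frac1n\Tr\mathbf R,\qquad \Lambda_n=m_n-s,
\]
and
\[
\gamma=|1-qw^2|,\qquad N=nv,\qquad \theta=\frac1{nv\gamma},\qquad V=2d^3 .
\]
We work in the domain
\[
\mathbb D=\{z:\ |u|\le\rho+v,\ 0<v\le2V\},
\]
where $\gamma$ has the order of $\sqrt{|\rho-|u||+v}$. Thus $1/\theta$ is roughly the number of eigenvalues within distance $v$ of $u$. Constants $c,C>0$ depend only on $d$, and $n$ is assumed large. Let $\Omega_n$ be the event of Theorem \ref{HYthm} in the Appendix; it satisfies $\Pr(\Omega_n^c)\le Cn^{-79/80}$.

\begin{thm}\label{stieltjes}
There are constants $A_0,\mu>0$ and real constants $c_+,c_-$, depending only on $d$, such that for $|u|\le\rho$, $v\le V$ and $nv\gamma\ge A_0$,
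\[
\Big|\E(\Lambda_n(z)\mid\Omega_n)-\frac1n\Big(\frac{c_+}{z-\rho}+\frac{c_-}{z+\rho}\Big)\Big|\le\frac C{nv}\,(\theta^\mu+v^\mu).
\]
\end{thm}

\subsection{Sketch of the Proof}

\noindent{\bf 1.} Following \cite{GT}, we bound $\Delta_n$ by integrals of $\E\Lambda_n$ along vertical lines which start at height of order $n^{-1}(\rho-|u|)^{-1/2}$. The bound $C/(nv)$ would cost a logarithm. The factor $\theta^\mu+v^\mu$ in Theorem \ref{stieltjes} removes it.

\noindent{\bf 2.} We replace $\mathbf R$ by the non-backtracking resolvent $\mathbf S$, whose entries on a single edge vanish for the infinite tree. The normalized trace of $\mathbf S$ is a multiple of $\Lambda_n$, and one switching gives a quadratic equation for it (Lemma \ref{key}). Switching equations of this kind appear in \cite{BHKY,BH} for growing degree. A test function adapted to the square root edge turns the equation into a second moment bound.

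\noindent{\bf 3.} This needs the entries of $\mathbf S$ to be small as soon as $nv$ exceeds a constant, whereas the local law of \cite{HY} requires $nv\ge(\log n)^C$. We close the gap by induction on scales, a method used in \cite{CMS,GT} for Wigner matrices and in \cite{BKY} for graphs of growing degree. In each step we insert trees into a slightly smaller graph. This is a variant of the local resampling of \cite{BHY,HY}. Our induction runs over $n$, and a high order finite difference in $v$ makes the steps long enough to absorb the union bounds.

\noindent{\bf 4.} The Appendix contains the auxiliary lemmas and the statement of the local law of \cite{HY}, which is the only deep result that we quote.

\section{The Kolmogorov Distance and Stieltjes Transforms}

The following is a form of the smoothing inequality with variable height used in \cite[Section 2]{GT}.

\begin{prop}\label{smooth}
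Let $H$ be the distribution function of a compactly supported law, and let $A_1\ge1$. Then
\[
\sup_x|H(x)-F(x)|\le\frac2\pi\sup_{u,y}\Big|\int_y^\infty\re(s_H-s)(u+iv)\,dv\Big|+\frac{C(d,A_1)}n,
\]
where the supremum is over $|u|<\rho$ and $y>0$ with $ny\sqrt{\rho-|u|}\ge A_1$.
\end{prop}

\begin{proof}
In this proof $C$ may depend on $A_1$. Call the left side $\Delta$. By reflection we may assume $\Delta=\sup(H-F)$. Put $\varepsilon=(24A_1/n)^{2/3}$. The density of $F$ is at most $C\sqrt{\rho-|x|}$, so $F$ has mass at most $C/n$ within $\varepsilon$ of $\pm\rho$. Since $H$ is monotone, either $\Delta\le C/n$, or there is $x$ with
\[
\kappa:=\rho-|x|\ge\varepsilon,\qquad H(x)-F(x)\ge\Delta-C/n.
\]
Take $y=2A_1/(n\sqrt\kappa)$ and $u=x+3y$. Then $6y\le\kappa/2$, so the pair $(u,y)$ is allowed. Also $H-F\ge\Delta-C/n$ throughout $[u-3y,u+3y]$, and we may assume that this lower bound is positive.

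The Poisson kernel $p_y$ of width $y$ has mass greater than $3/4$ on $[-3y,3y]$. Hence
\[
\tfrac34(\Delta-C/n)-\tfrac14\Delta\le\big((H-F)*p_y\big)(u)=\frac1\pi\int_y^\infty\re(s_H-s)(u+iv)\,dv.
\]
The equality follows from $\int_y^\infty\re(t+iv)^{-1}dv=\arctan(t/y)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $H(x)=\E(\mathcal F_n(x)\mid\Omega_n)$, so that $s_H-s=\E(\Lambda_n\mid\Omega_n)$. A switching of two edges is a perturbation of bounded rank, so it changes $\mathcal F_n(x)$ by at most $C/n$. By \eqref{cond}, $\sup_x|H(x)-F_n(x)|\le C/n$. We apply Proposition \ref{smooth} to $H$ and split the integral at height $V$.

\subsection{Estimation of the Integral over $v\ge V$}

If the neighbourhood of radius $k$ of the vertex $i$ is a tree, then $(\mathbf A^k)_{ii}=\int x^kdF$. Both numbers are always at most $d^k$. Expand $\Lambda_n$ in powers of $1/z$ and use Lemma \ref{pairings}(a). For $v\ge V$ this gives
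\[
\E|\Lambda_n(z)|\le\frac Cn\sum_{k\ge1}\frac{d^kq^{2k}}{v^{k+1}}\le\frac C{nv^2}.
\]
Since $\Pr(\Omega_n)\ge1/2$, this part of the integral is at most $C/n$.

\subsection{Estimation of the Integral over $v\le V$}

Let $y\le v\le V$, where $ny\sqrt{\rho-|u|}\ge A_1$. By Lemma \ref{wfacts} we have $\theta\le Cy/(A_1v)$. For a large constant $A_1$, Theorem \ref{stieltjes} therefore applies. Its error term contributes at most
\[
\frac Cn\int_y^V\big((y/v)^\mu+v^\mu\big)\frac{dv}v\le\frac Cn.
\]
The constants $c_\pm$ are real and $\int_0^\infty|\re(t+iv)^{-1}|\,dv\le\pi/2$ for real $t$. So the explicit term also contributes at most $C/n$. This proves Theorem \ref{main}.\qed

\section{Proof of Corollary \ref{cormain}}

Theorem \ref{main} gives the bound for indicators of closed half-lines, and by taking limits for open ones. Up to an additive constant, a bounded monotone function is an integral of such indicators with total weight equal to its variation. The Jordan decomposition of $h$ gives the first assertion. For the others, take the indicator of $\{|x|\ge\rho\}$ or of a single point.\qed

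\section{The Non-Backtracking Resolvent}

Give each vertex $d$ labelled half-edges. There are $D=nd$ of them, and $[a]$ denotes the vertex of $a$. A pairing is an involution $a\mapsto a'$ without fixed points; we identify it with its permutation matrix $\mathbf P$. We realize $\mathcal G_n$ by a pairing chosen uniformly among the simple ones, that is, those without loops or multiple edges. With $J_{ai}=\one\{[a]=i\}$ we have $\mathbf A=\mathbf J^T\mathbf P\mathbf J$. Define
\begin{equation}\label{defS}
\mathbf B=w(\mathbf J\mathbf J^T-\mathbf I),\qquad \mathbf S=(\mathbf B^{-1}-\mathbf P)^{-1},
\end{equation}
and
\[
\tau=\frac{\Tr\mathbf S}D,\qquad\omega=\frac{\Tr\mathbf{SP}}D,\qquad Q=\frac{\Tr\mathbf S^2+\Tr(\mathbf{SP})^2}{D^2}.
\]
Let $X(a,b)$ be the largest modulus of an entry of $\mathbf S$ with both indices in $\{a,a',b,b'\}$, and let $X_a=X(a,a)$. We write $X=X(a,b)$ when $a,b$ are uniform, independent of each other and of the graph. By Jensen's inequality, $|\tau|^p\le\E(X^p\mid\mathbf P)$ for $p\ge1$.

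From now on $z\in\mathbb D$. Lemma \ref{ident} shows that $\mathbf S$ exists, is symmetric, and satisfies
\begin{gather}
\tau=\frac{d-2}d\Lambda_n,\qquad\omega=\alpha\tau,\qquad\text{where }\ \alpha=\frac{1-qw^2}{(d-2)w},\label{exact}\\
\frac1D\sum_b|S_{ab}|^2\le C\frac{\gamma+X_a}N,\qquad|Q|\le\frac2{D^2}\sum_{a,b}|S_{ab}|^2\le C\frac{\gamma+|\tau|}N.\label{ward}
\end{gather}
It also shows that $\tau$ lies in a deterministic half-plane $\mathbb K$ on which $|\alpha-\zeta|\ge c(\gamma+|\zeta|)$. On $\mathbb K$ the function $\varphi_0(\zeta)=\bar\zeta/(\alpha-\zeta)$ therefore obeys
\begin{equation}\label{phi}
|\varphi_0(\zeta)|\le\frac{C|\zeta|}{\gamma+|\zeta|},\qquad|\nabla\varphi_0(\zeta)|\le\frac C{\gamma+|\zeta|}.
\end{equation}
Together with \eqref{exact} and \eqref{ward}, this gives
\begin{equation}\label{phi2}
(\omega-\tau^2)\varphi_0(\tau)=|\tau|^2,\qquad(|\omega|^2+|Q|)\,|\varphi_0(\tau)|\le C\Big(|\tau|^3+\frac{|\tau|}N\Big).
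\end{equation}

Given a set $\Omega$ of simple pairings and a threshold $\delta\in(0,1]$, write $\E^*\xi=\E\,\xi\one_\Omega$ and
\[
\beta=\E^*(1+X)^4\one\{X>\delta\}+\Pr(\Omega^c)+\frac1n .
\]
All exceptional events will be measured by $\beta$. Note that $\Pr\{X>\delta\}\le\beta$.

\subsection{The Key Lemma}

\begin{lem}\label{key}
Let $\delta\le1/16$ and let $\varphi:\mathbb K\to\mathbb C$ be measurable with $|\varphi|\le C$. Then
\[
\big|\E^*(\omega-\tau^2-\omega^2-Q)\varphi(\tau)\big|\le C\,\E^*\one\{X\le\delta\}\big(X^3|\varphi(\tau)|+X\operatorname{osc}\varphi\big)+C\beta,
\]
where $\operatorname{osc}\varphi$ is the supremum of $|\varphi(\zeta)-\varphi(\tau)|$ over $\zeta\in\mathbb K$ with $|\zeta-\tau|\le C(\gamma+X)/N$.
\end{lem}

\begin{proof}
Call $(\mathbf P,a,b)$ switchable if $b\notin\{a,a'\}$ and replacing the pairs $aa',bb'$ by $ab,a'b'$ gives a simple pairing $\widetilde{\mathbf P}$. Otherwise put $\widetilde{\mathbf P}=\mathbf P$. Given $\mathbf P$ and $a$, all but $C$ choices of $b$ are switchable.

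Map each switchable triple to $(\widetilde{\mathbf P},a,a')$ and fix the other triples. This is an involution, so $(\widetilde{\mathbf P},a)$ has the law of $(\mathbf P,a)$. Marking the quantities of $\widetilde{\mathbf P}$ by a tilde, we get
\begin{equation}\label{stein}
\E^*\omega\varphi(\tau)=\E\,\widetilde S_{a,\widetilde{\mathbf P}a}\,\varphi(\widetilde\tau)\,\one\{\widetilde{\mathbf P}\in\Omega\}.
\end{equation}
Let $\mathcal E$ be the event that the triple is switchable, that $\mathbf P,\widetilde{\mathbf P}\in\Omega$, and that $X\le\delta$. Then $\Pr(\mathcal E^c)\le C\beta$. Distinguishing whether $|\widetilde S_{a,\widetilde{\mathbf P}a}|$ exceeds $\delta$, we see that $\mathcal E^c$ contributes at most $C\beta$ to \eqref{stein}.

On $\mathcal E$, the matrix $\mathbf W=\widetilde{\mathbf P}-\mathbf P$ is supported on $U=\{a,a',b,b'\}$ and $\|\mathbf W\mathbf S_{UU}\|\le1/2$. By \eqref{defS},
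\[
\widetilde{\mathbf S}=\mathbf S+\mathbf S_{\cdot U}(\mathbf I-\mathbf W\mathbf S_{UU})^{-1}\mathbf W\mathbf S_{U\cdot}.
\]
Taking the trace and using \eqref{ward} gives $|\widetilde\tau-\tau|\le C(\gamma+X)/N$. Expanding the inverse gives $\widetilde S_{ab}=Z+O(X^3)$, where
\begin{align*}
Z={}&S_{ab}+S_{aa}S_{bb}+S_{aa'}S_{bb'}+S_{ab}^2+S_{ab'}S_{a'b}\\
&-S_{aa}S_{a'b}-S_{aa'}S_{ab}-S_{ab}S_{bb'}-S_{ab'}S_{bb}.
\end{align*}
So, up to the stated error, \eqref{stein} equals $\E\,Z\varphi(\tau)\one_{\mathcal E}$. Since $|Z|\le C(X+X^2)$, this differs from $\E^*Z\varphi(\tau)$ by at most $C\beta$.

The constant vector is an eigenvector of $\mathbf S$ with eigenvalue $qw/(1-qw)$, which is bounded on $\mathbb D$. Averaging over $a$ and $b$ therefore gives
\[
\E(Z\mid\mathbf P)=\tau^2+\omega^2+Q+O\big((1+|\tau|)/n\big).
\]
As $\E^*|\tau|\le1+\beta$, the lemma follows.
\end{proof}

\begin{cor}\label{tail}
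If $N^{-1/10}\le\delta\le c$, then
\[
\Pr\{|\tau|\ge2\delta^{5/4}\}\le C\delta^{-3}\big(\beta+e^{-N^{1/3}}\big).
\]
\end{cor}

\begin{proof}
Put $t=\delta^{5/4}$ and
\[
\chi(\zeta)=\min\{1,\exp(\sqrt N(|\zeta|-2t))\}.
\]
We apply Lemma \ref{key} to $\varphi=\varphi_0\chi$. Let $X\le\delta$. Within distance $C/N$ of $\tau$, the function $\chi$ varies by at most a factor $2$. If $|\tau|\ge t$, then \eqref{phi} gives $\operatorname{osc}\varphi\le CN^{-1/2}\chi(\tau)$. If $|\tau|<t$, then $\operatorname{osc}\varphi\le Ce^{-t\sqrt N}$.

By Jensen's inequality, $\E^*|\tau|^p\chi(\tau)\le\delta^p\E^*\chi(\tau)+\beta$ for $p=1,3$. Using \eqref{phi2} and $N^{-1/2}\le\delta^3$, we obtain
\[
t^2\big(\E^*\chi(\tau)-e^{-t\sqrt N}\big)\le\E^*|\tau|^2\chi(\tau)\le C\delta^3\E^*\chi(\tau)+Ce^{-t\sqrt N}+C\beta .
\]
Since $t^2=\delta^{5/2}$, the first term on the right can be absorbed on the left. Finally $\chi=1$ on $\{|\zeta|\ge2t\}$, and $t\sqrt N\ge N^{1/3}$.
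\end{proof}

\subsection{Insertion of Trees}\label{insertion}

Let $\ell\ge1$ and $M=q^\ell$. Let $\mathcal T$ be the forest made of two copies of the following tree: an edge of the infinite $d$-regular tree, together with all vertices within distance $\ell-1$ of it. The four half-edges of the two central edges are called roots. Behind each root $r$ lie $M$ unpaired half-edges, called leaves. Number all the leaves $1,\dots,4M$, and let $I_r$ be the set of those behind $r$. The forest has an even number $n_\ell\le4M$ of vertices.

Put $n_0=n-n_\ell$. Take $\mathcal G_{n_0}$ and $4M$ independent uniform half-edges $c_1,\dots,c_{4M}$ in it. If they lie on distinct edges, cut these edges, pair $c_i$ with leaf $i$, and pair $c_{2j-1}'$ with $c_{2j}'$. This gives a pairing on $n$ vertices. Let $X^+$ be the largest modulus of an entry of its matrix \eqref{defS} between two roots. If the edges are not distinct, put $X^+=0$.

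By Lemma \ref{coupling}, the law of $X^+$ is within total variation distance $CM^2/n$ of the law of $X$ for $\mathcal G_n$. In the next lemma $\mathbf S$ and $X(\cdot,\cdot)$ refer to $\mathcal G_{n_0}$.

\begin{lem}\label{insert}
Let $X_*=\max_{i<j}X(c_i,c_j)$. If $M^2X_*\le c$, then
\[
X^+\le\max_r\Big|\frac1M\sum_{i\in I_r}S_{c_ic_i}\Big|+\frac1M\sum_{i\ne j}|S_{c_ic_j}|+CM^3X_*^2 .
\]
\end{lem}

\begin{proof}
Let $\mathbf P_{\mathcal T}$ be the partial pairing of the forest, and put
\[
\mathbf S^{\mathcal T}=(\mathbf B^{-1}-\mathbf P_{\mathcal T})^{-1}=\sum_{k\ge0}\mathbf B(\mathbf P_{\mathcal T}\mathbf B)^k .
\]
The sum is finite. The entry $S^{\mathcal T}_{ab}$ is $w^j$ if a path enters $[a]$ through $a$, visits $j$ vertices and exits through $b$, and it is $0$ otherwise. So it vanishes between roots. Between a root $r$ and a leaf $i$ it equals $w^\ell\one\{i\in I_r\}$.

Let $U=\{c_i,c_i':i\le4M\}$. Let $\mathbf W$ be the sum of two $U\times U$ matrices: the change of the pairing inside $U$, and the leaf block of $\mathbf S^{\mathcal T}$ placed on the indices $c_i$. By the Schur complement formula, the new entry between roots $r$ and $t$ is
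\[
\mathbf y_r^T\mathbf S_{UU}(\mathbf I-\mathbf W\mathbf S_{UU})^{-1}\mathbf y_t,\qquad\mathbf y_r=w^\ell\sum_{i\in I_r}\mathbf e_{c_i}.
\]
Here $|w|^{2\ell}\le1/M$, so $\|\mathbf y_r\|\le1$. Also $\|\mathbf W\|\le6M$ and $\|\mathbf S_{UU}\|\le8MX_*$. Expanding the inverse proves the lemma.
\end{proof}

\subsection{Entries of the Non-Backtracking Resolvent}

Put $L_n=(\log n)^{400}$ and $\mu=\min\{c_1/2,1/20\}$, with $c_1$ from Theorem \ref{HYthm}. For $N\ge L_n$, the entries are controlled by Corollary \ref{HYcor}.

Large entries at smaller $N$ are controlled by larger heights. Let $N\le2L_n$, and let $K^*$ be the first of the numbers $K=2,4,8,\dots$ for which $X(u+iKv)\le1$ or $KN\ge L_n$. On $\Omega_n$, Corollary \ref{HYcor} and Lemma \ref{regular}(a) give $X(z)\le CK^*$. Hence, for $\Omega=\Omega_n$,
\begin{equation}\label{dyadic}
\E^*(1+X)^4\one\{X>\delta\}\le C\Pr\{X>\delta\}+C\sum_{\substack{K=2,4,\dots\\KN<L_n}}K^4\Pr\{X(u+iKv)>1\}.
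\end{equation}

\begin{lem}\label{weak}
Let $\nu=\mu/50$. There is a constant $A$ such that, for all $n$ and all $z\in\mathbb D$ with $A\le N\le8L_n$,
\[
\Pr\{X>N^{-\mu}\}\le\exp(-N^\nu).
\]
\end{lem}

\begin{proof}
Since $N\le2Vn$, a large $A$ forces both $N$ and $n$ to be large. No constant below depends on $A$. As $400\nu\le2/5$, we have $n^{-1/2}\le\exp(-(2N)^\nu)$ throughout the stated range. For $N\ge L_n$, Corollary \ref{HYcor} bounds the probability by $C(N^{4\mu}n^{-1}+n^{-79/80})\le n^{-1/2}$, as required.

Now let $A\le N<L_n$. We use induction on $n$, so assume the lemma for all smaller graphs. Set
\[
\delta=2^{101}N^{-\mu},\qquad h=N^{-\mu/99},\qquad p=\exp\big(-(N(1+h/2))^\nu\big).
\]
Since $N^\nu h$ is a positive power of $N$, we have
\begin{equation}\label{gain}
p\le N^{-1}\exp(-N^\nu).
\end{equation}
Choose $\ell$ with $\delta^{-1/10}\le M<q\delta^{-1/10}$, and use the construction of Section \ref{insertion}. Until the last step, $\mathbf S,X,\tau,\beta$ refer to $\mathcal G_{n_0}$, with $\Omega=\Omega_{n_0}$.

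\emph{Step 1: from larger heights to $z$.} For $1\le j\le100$ put $z_j=u+iv(1+jh)$. Then $N(1+h/2)\le n_0\im z_j\le8L_{n_0}$. By the induction hypothesis, $X(z_j)\le N^{-\mu}$ for all $j$, except with probability $100p$. In that case Lemma \ref{regular}(b) gives
\[
X(z)\le2^{100}N^{-\mu}+Ch^{100}\le\delta.
\]
The induction hypothesis also bounds the sum in \eqref{dyadic} by $Cp$. Therefore $\beta\le Cp$.

\emph{Step 2: diagonal entries.} We have $\Pr\{X_*>\delta\}\le CM^2p$. By Corollary \ref{tail} and Markov's inequality, the bounds
\[
|\tau|\le2\delta^{5/4},\qquad\frac1{n_0d}\sum_a|S_{aa}|\one\{|S_{aa}|>\delta\}\le\delta^2
\]
fail with probability at most $C\delta^{-3}p$. Given the graph, the variables $S_{c_ic_i}\one\{|S_{c_ic_i}|\le\delta\}$ are independent and identically distributed. Apply Hoeffding's inequality to them. Outside the events just excluded and one of probability $Ce^{-c\sqrt M}$,
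\[
\max_r\Big|\frac1M\sum_{i\in I_r}S_{c_ic_i}\Big|\le2\delta^{5/4}+\delta^2+\delta M^{-1/4}.
\]

\emph{Step 3: off-diagonal entries.} Call a pair $\{i,j\}$, $i\ne j$, heavy if $X_{c_i},X_{c_j}\le\delta$ and $|S_{c_ic_j}|>N^{-1/4}$. Given the graph and $c_i$, this has probability at most $CN^{-1/2}$, by \eqref{ward}.

Let $k=\lceil M^{1/4}\rceil$. Any $k^2$ pairs contain $k$ pairs forming a forest. For a fixed forest, integrate out one end vertex at a time. This shows that all its $k$ pairs are heavy with probability at most $(CN^{-1/2})^k$. So there are fewer than $k^2$ heavy pairs, except with probability $(CM^2N^{-1/2})^k\le e^{-k}$. If also $X_*\le\delta$, then
\[
\frac1M\sum_{i\ne j}|S_{c_ic_j}|\le\frac{2k^2\delta}M+16MN^{-1/4}\le C\delta M^{-1/2}.
\]

\emph{Step 4: conclusion.} Outside the exceptional events, Lemma \ref{insert} gives $X^+\le C\delta^{41/40}\le N^{-\mu}$. Thus, for $\mathcal G_n$,
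\[
\Pr\{X>N^{-\mu}\}\le C\delta^{-3}p+C\exp(-M^{1/4})+CM^2/n .
\]
We have $M^{1/4}\ge cN^{\mu/40}$ and $\nu<\mu/40$. With \eqref{gain}, the right side is at most $\exp(-N^\nu)$ if $A$ is large.
\end{proof}

At large heights $\Pr(\Omega_n^c)$ is too big to serve as an error term, but there the event $\Omega_n$ is not needed. Call $\Omega$ \emph{admissible} at $z$ in either of two cases:
\begin{itemize}
\item $\Omega=\Omega_n$ and $v\le2n^{-1/20}$;
\item $\Omega$ is the set of all simple pairings and $v\ge\frac12n^{-1/20}$.
\end{itemize}

\begin{prop}\label{apriori}
Fix $\varepsilon>0$. Let $N\ge A$, let $\Omega$ be admissible at $z$, and let $N^{-\mu}+\varepsilon v^\mu\le\delta\le1$. Then
\[
\beta\le C(d,\varepsilon)\,\bar\beta,\qquad\text{where }\ \bar\beta=N^{-3}+n^{-1}v^{-1/4}.
\]
\end{prop}

\begin{proof}
Suppose first that $\Omega=\Omega_n$. Then $\Pr(\Omega^c)\le Cn^{-79/80}\le Cn^{-1}v^{-1/4}$. If $N<L_n$, Lemma \ref{weak} and \eqref{dyadic} bound the first term of $\beta$ by $CN^{-3}$. If $N\ge L_n$, Corollary \ref{HYcor} bounds it by $C\delta^{-4}/n\le C\bar\beta$.

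In the second case, the part of the expectation coming from $\Omega_n$ is again at most $C\bar\beta$. It remains to treat $\Omega_n^c$, where we only know that $X\le C/v\le Cn^{1/20}$.

Let $\psi$ be $0$ on $[0,\delta/2]$, $1$ on $[\delta,\infty)$ and linear in between. Define
\[
f(\mathbf P)=D^{-2}\sum_{a,b}\psi(X(a,b))
\]
for all pairings. By Corollary \ref{HYcor}, $\E f\le n^{-1/2}$. A switching changes the partners of four half-edges. It changes $\mathbf R$ by a matrix of bounded rank, hence of trace norm at most $C/v$. By \eqref{SR}, it therefore changes $f$ by at most $C/(nv\delta)\le Cn^{-9/10}$.

Lemma \ref{pairings}(b) now gives $\Pr\{f>n^{-1/3}\}\le C\exp(-cn^{2/15})$. Hence
\[
\E(1+X)^4\one\{X>\delta\}\one_{\Omega_n^c}\le Cn^{1/5}\big(n^{-1/3}n^{-79/80}+e^{-cn^{2/15}}\big)\le C/n.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{stieltjes}}

In this section we take
\[
\delta=2N^{-\mu}+\varepsilon v^\mu,\qquad\Psi=(\delta+\sqrt\theta)\gamma^2\theta+\bar\beta,\qquad\sigma_n=\E\min\{X,\delta\}^2,
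\]
with a small constant $\varepsilon$ chosen below. Since $N=1/(\theta\gamma)$ and $\gamma\le2$, the threshold $\delta$ is small when $\varepsilon$ and $\theta$ are small.

\subsection{Estimation of the Second Moments}

\begin{prop}\label{second}
There are constants $\varepsilon,\theta_0>0$ such that, if $\theta\le\theta_0$ and $\Omega$ is admissible at $z$, then
\[
\sigma_n\le C(\gamma^2\theta+\bar\beta),\qquad\E^*|\tau|^2\le C\Psi.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{key} to $\varphi_0$. By \eqref{phi}, $\operatorname{osc}\varphi_0\le C\theta(\gamma+X)$. Also $\E^*|\tau|^3\le\delta\sigma_n+\beta$. Using \eqref{phi2} and $1/N=\gamma\theta$, we obtain
\[
\E^*|\tau|^2\le C\big(\gamma\theta\,\E^*|\tau|+\delta\sigma_n+\gamma\theta\sqrt{\sigma_n}+\theta\sigma_n+\beta\big).
\]
The Cauchy--Schwarz inequality and the inequality $2xy\le x^2+y^2$ then give
\begin{equation}\label{tau2}
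\E^*|\tau|^2\le C(\delta+\sqrt\theta)(\sigma_n+\gamma^2\theta)+C\beta .
\end{equation}

Next we bound $\sigma_n$ by inserting trees of a fixed depth $\ell$, assuming $M^2\delta\le c$. We keep the same $z$ and $\delta$. For $\mathcal G_{n_0}$ we take any admissible $\Omega$, and $\tau,\beta,\E^*$ now refer to that graph. Independence of the $c_i$ and \eqref{ward} give
\begin{align*}
\E^*\Big|\frac1M\sum_{i\in I_r}S_{c_ic_i}\Big|^2&\le\E^*|\tau|^2+\frac{\sigma_{n_0}+\beta}M,\\
\E^*\Big(\frac1M\sum_{i\ne j}|S_{c_ic_j}|\Big)^2&\le CM^2\theta\,(\gamma^2+\E^*|\tau|^2),\\
\E\,X_*^4\one\{X_*\le\delta\}&\le CM^2\delta^2\sigma_{n_0}.
\end{align*}
The event $\Omega^c\cup\{X_*>\delta\}$ has probability at most $CM^2\beta$. Lemmas \ref{insert} and \ref{coupling} yield
\[
\sigma_n\le C\Big(\frac1M+M^8\delta^2\Big)\sigma_{n_0}+C(1+M^2\theta)\E^*|\tau|^2+CM^2(\gamma^2\theta+\beta),
\]
with $C$ independent of $M$ and $\varepsilon$.

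Substitute \eqref{tau2} for the graph $\mathcal G_{n_0}$. Choose first $M$ large, and then $\varepsilon$ and $\theta_0$ small. By Proposition \ref{apriori},
\[
\sigma_n\le\tfrac12\sigma_{n-n_\ell}+C(\gamma^2\theta+\bar\beta).
\]
The same argument, with the same $z$ and $\delta$, applies to every graph size between $2n/3$ and $n$. We iterate $\lceil\log_2n\rceil$ times and use $\sigma\le1$ and $\bar\beta\ge c/n$. This proves the first assertion. The second follows from \eqref{tau2}.
\end{proof}

\subsection{Estimation of the Expectation}

Let $z$ be as in Theorem \ref{stieltjes}. Take $\Omega=\Omega_n$ if $v\le n^{-1/20}$, and the set of all simple pairings otherwise. The disc $|z'-z|\le v/10$ lies in $\mathbb D$, and $\Omega$ is admissible on it. The values of $\gamma$, $\theta$ and $\Psi$ on the disc are comparable to those at $z$. For large $A_0$, Proposition \ref{second} and Cauchy's formula give
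\begin{equation}\label{cauchy}
\E^*|\tau|+v\,\E^*|\tau'|\le C\sqrt\Psi,
\end{equation}
where the prime denotes $d/dz$.

Apply Lemma \ref{key} with $\varphi=1$. By \eqref{exact} and Proposition \ref{second},
\[
|\alpha\,\E^*\tau-\E^*Q|\le C(\E^*|\tau|^2+\delta\sigma_n+\beta)\le C\Psi .
\]
Lemma \ref{ident} states that $nQ=k_0+k_1m_n+k_2m_n'$, with bounded coefficients $k_j(w)$. Write $m_n=s+\frac d{d-2}\tau$ and use \eqref{cauchy}. Since $|s'|\le C/\gamma\le Cn$ and $N^{-2}=\gamma^2\theta^2\le\Psi$, we get
\[
\Big|\E^*Q-\frac{k_2s'}n\Big|\le C\Big(\frac1n+\frac{\sqrt\Psi}N+\Pr(\Omega^c)\Big)\le C\Psi.
\]
Dividing by $\alpha$, whose modulus has order $\gamma$, gives
\begin{equation}\label{almost}
\Big|\E^*\Lambda_n-\frac d{d-2}\,\frac{k_2s'}{n\alpha}\Big|\le\frac{C\Psi}\gamma .
\end{equation}

We now identify the explicit term. We have
\[
s'=-\frac{w^2(1+w^2)}{(1-w^2)^2(1-qw^2)},\qquad(1-qw^2)^2=w^2(z^2-\rho^2).
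\]
Hence $\frac d{d-2}k_2s'/\alpha=k(w)/(z^2-\rho^2)$, where $k$ is a rational function with real coefficients and finite poles only at $0,\pm1$. Near $z=\pm\rho$ we have $|w\mp q^{-1/2}|\le C\gamma$. Therefore
\[
\frac{k(w)}{z^2-\rho^2}=\frac{c_+}{z-\rho}+\frac{c_-}{z+\rho}+O(1/\gamma),\qquad c_\pm=\pm\frac{k(\pm q^{-1/2})}{2\rho}\in\mathbb R.
\]
The remainder contributes $O(1/(n\gamma))=O(\Psi/\gamma)$ to \eqref{almost}. Since $\gamma\ge c\sqrt v$ and $1/N\le2\theta$,
\[
\frac\Psi\gamma=\frac{\delta+\sqrt\theta}N+\frac\theta{N^2}+\frac1{n\gamma v^{1/4}}\le\frac CN(\theta^\mu+v^\mu).
\]

It remains to replace $\E^*\Lambda_n$ by $\E(\Lambda_n\mid\Omega_n)$. If $\Omega=\Omega_n$, divide by $\Pr(\Omega_n)$. This changes the explicit term by at most $Cn^{-79/80}/N$. In the other case, a switching changes $\Lambda_n$ by at most $C/N$, so \eqref{cond} bounds the difference by $Cn^{-1/5}/N$. Both errors are at most $C\theta^\mu/N$, because $\theta\ge c/n$. Theorem \ref{stieltjes} is proved.\qed

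\section{Appendix}

\subsection{Random Pairings and the Local Law}

A switching replaces two pairs $aa',bb'$ of a pairing by $ab,a'b'$.

\begin{lem}\label{pairings}
(a) In $\mathcal G_n$, the neighbourhoods of radius $k$ of two independent uniform edges are disjoint trees with probability at least $1-Cq^{2k}/n$. The same bound holds for the neighbourhood of one vertex to be a tree.

(b) Let $f$ be a function on all pairings which changes by at most $L$ under every switching. Then, for $\mathcal G_n$,
\[
\Pr\{|f-\E f|>t\}\le C\exp(-ct^2/(nL^2)).
\]
\end{lem}

\begin{proof}
A uniform pairing is simple with probability at least $c$, see \cite{Wo}. So it suffices to treat uniform pairings. For (a), the neighbourhoods are exposed by at most $Cq^k$ pairs. If $q^{2k}\le cn$, each pair hits a previously seen vertex with conditional probability at most $Cq^k/n$. Otherwise there is nothing to prove.

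For uniform pairings, (b) is \cite[Theorem 2.19]{Wo}. Conditioning on simplicity moves the mean by at most $CL\sqrt n$, which only affects the constants.
\end{proof}

For $f$ as in (b), H\"older's inequality with the fourth moment gives
\begin{equation}\label{cond}
|\E(f\mid\Omega_n)-\E f|\le CL\sqrt n\,\Pr(\Omega_n^c)^{3/4}\le CLn^{-1/5}.
\end{equation}

The next theorem is contained in \cite[Proposition 2.1 and Theorem 4.2]{HY}. We use the formulation in \cite[Section 3]{HYn}, with the parameter $\mathfrak c$ there at most $1/80$, and convert it to our normalization.

\begin{thm}[Huang and Yau]\label{HYthm}
There are constants $c_0,c_1>0$ and events $\Omega_n$ with $\Pr(\Omega_n^c)\le Cn^{-79/80}$ on which the following holds, with $r=c_0\log n$.

(i) Every neighbourhood of radius $100r$ of a vertex contains at most one cycle.

(ii) For all vertices $i,j$ and all $z\in\mathbb D$ with $N\ge(\log n)^{400}$,
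\[
|R_{ij}-R^{\rm loc}_{ij}|\le CN^{-c_1}.
\]
Here $R^{\rm loc}_{ij}$ is the resolvent entry of the $d$-regular graph obtained by attaching infinite trees to the neighbourhood of radius $r$ of $\{i,j\}$.
\end{thm}

\begin{cor}\label{HYcor}
Let $z\in\mathbb D$ and $N\ge L_n$. Then $X\le C$ on $\Omega_n$. Moreover, for $\frac12N^{-\mu}\le\delta\le1$,
\[
\Pr(\{X>\delta\}\cap\Omega_n)\le C\delta^{-4}/n.
\]
\end{cor}

\begin{proof}
For a $d$-regular graph and large $|z|$, the resolvent equals $s\sum_kw^k\mathbf A_k$, where $\mathbf A_k$ counts non-backtracking walks of length $k$. Such walks from $i$ to $j$ never enter the attached trees. By (i), there are at most three of each length. So the series represents $R^{\rm loc}_{ij}$ for all $z$ in the upper half-plane, and it is bounded. With \eqref{SR}, this gives the first claim.

Suppose that the neighbourhoods of radius $k$ of the edges $aa'$ and $bb'$ are disjoint trees. Then, up to $C(q^{-k/2}+N^{-c_1})$, the entries of $\mathbf R$ on their four endpoints are $s$ on the diagonal, $sw$ along each edge, and $0$ otherwise. For these values the corresponding entries of \eqref{SR} vanish. Hence $X\le C(q^{-k/2}+N^{-c_1})$. Choose $k$ with $q^{-k/2}$ of order $c\delta$ and apply Lemma \ref{pairings}(a).
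\end{proof}

\begin{lem}\label{coupling}
In the construction of Section \ref{insertion}, the laws of $X^+$ and of $X$ for $\mathcal G_n$ differ by at most $CM^2/n$ in total variation.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the set of simple pairings on $n$ vertices which extend $\mathcal T$ and pair no two leaves. By Lemma \ref{pairings}(a), the surroundings of two uniform edges of $\mathcal G_n$ form such a copy of $\mathcal T$, except with probability $CM^2/n$. Given the copy, the pairing is uniform on $\mathcal P$ up to relabelling. So it suffices to show that our construction is within $CM^2/n$ of the uniform law on $\mathcal P$.

Record the output $\mathbf P$ together with the half-edges $e_j=c_{2j-1}'$, $j\le2M$. These data determine the input. Indeed, $c_i$ is the partner of leaf $i$, and the old pairs join $c_{2j-1}$ to $e_j$ and $c_{2j}$ to $\mathbf Pe_j$. Thus we have a bijection between the tuples $(\mathbf P^0,c_1,\dots,c_{4M})$ and $(\mathbf P,e_1,\dots,e_{2M})$ for which the operation is defined and both pairings are simple.

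For each simple $\mathbf P^0$, a tuple $(c_i)$ qualifies if its edges are at mutual distance at least $2$. For each $\mathbf P\in\mathcal P$, a tuple $(e_j)$ qualifies if its edges are at mutual distance at least $2$ and at distance at least $3$ from $\mathcal T$. In both cases this excludes a fraction at most $CM^2/n$ of the tuples. The lemma follows.
\end{proof}

\subsection{Auxiliary Bounds for Resolvent Matrices}

\begin{lem}\label{wfacts}
On $\mathbb D$, the quantities $|w|$, $|1-w^2|$ and $|1-qw|$ have order one. The quantities $\gamma$, $|\alpha|$ and $|\im w|$ have order $\sqrt{|\rho-|u||+v}$. Moreover,
\[
|\im s|\le\frac{qd}{(d-2)^2}|\im w|,\qquad\im\alpha\ge\frac{2q}{d-2}|\im w| .
\]
\end{lem}

\begin{proof}
The function $\sqrt q\,w(\sqrt q\,z)$ is the Stieltjes transform of the semicircle law, for which the orders of $|w|$, $\gamma$ and $|\im w|$ are standard. Next, $(1-w)(1-qw)=w(z-d)$, and $|z-d|\ge c$ on $\mathbb D$. The two inequalities follow from $|w|^2<1/q$ and
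\[
\im s=\frac{1+|w|^2}{|1-w^2|^2}\im w,\qquad(d-2)\im\alpha=(|w|^{-2}+q)|\im w|.\qedhere
\]
\end{proof}

Formula \eqref{SR} below is a resolvent form of the Ihara--Bass identity \cite{Ba}.

\begin{lem}\label{ident}
For every pairing and every $z$ in the upper half-plane, $\mathbf S$ exists. With $\mathbf Y=\mathbf I-w\mathbf P$, it satisfies
\begin{equation}\label{SR}
(1-w^2)\mathbf S=\mathbf Y\mathbf J\mathbf R\mathbf J^T\mathbf Y-w\mathbf Y .
\end{equation}
On $\mathbb D$, the relations \eqref{exact} and \eqref{ward} hold. The number $\tau$ lies in
\[
\mathbb K=\Big\{\zeta:\ \im\zeta\le\frac q{d-2}|\im w|\Big\},
\]
and $|\alpha-\zeta|\ge c(\gamma+|\zeta|)$ on $\mathbb K$. Finally,
\[
nQ=k_0+k_1m_n+k_2m_n',
\]
where the $k_j$ are rational functions of $w$ with real coefficients depending only on $d$, and with finite poles only at $0,\pm1$.
\end{lem}

\begin{proof}
We use $(\mathbf I+w\mathbf P)\mathbf Y=(1-w^2)\mathbf I$, $\mathbf J^T\mathbf J=d\mathbf I$ and $1+qw^2=zw$. They give
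\begin{align*}
(\mathbf I-\mathbf{BP})\mathbf Y&=(1-w^2)\mathbf I-w\mathbf J\mathbf J^T(\mathbf P-w\mathbf I),\\
(\mathbf I-\mathbf{BP})\mathbf Y\mathbf J&=w\mathbf J(z\mathbf I-\mathbf A).
\end{align*}
So $\mathbf I-\mathbf{BP}$ times the right side of \eqref{SR} equals $(1-w^2)\mathbf B$. Since $\mathbf B$ is invertible, $\mathbf S$ exists and \eqref{SR} holds. Solving for $\mathbf R$ gives
\begin{equation}\label{RS}
(1-w^2)\mathbf J\mathbf R\mathbf J^T=(\mathbf I+w\mathbf P)\mathbf S(\mathbf I+w\mathbf P)+w(\mathbf I+w\mathbf P).
\end{equation}

Next, direct computation gives
\begin{align*}
\mathbf J^T\mathbf Y^2\mathbf J&=(d-2)(1-w^2)\mathbf I+2w(z\mathbf I-\mathbf A),\\
\mathbf J^T\mathbf Y^2\mathbf P\mathbf J&=w^{-1}(1-w^2)(1-qw^2)\mathbf I-(1+w^2)(z\mathbf I-\mathbf A).
\end{align*}
Taking traces in \eqref{SR} now yields \eqref{exact}. More generally, $\mathbf J^Tp(\mathbf P)\mathbf J$ is a linear combination of $\mathbf I$ and $z\mathbf I-\mathbf A$ for every polynomial $p$. Since $\Tr\mathbf R^2=-nm_n'$, the formula for $Q$ follows.

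By \eqref{SR} and the Ward identity $\sum_j|R_{ij}|^2=|\im R_{ii}|/v$,
\[
\sum_b|S_{ab}|^2\le C+Cv^{-1}\big(|\im R_{[a][a]}|+|\im R_{[a'][a']}|\big).
\]
By \eqref{RS}, $|R_{[a][a]}-s|\le CX_a$. Also $|\im m_n|\le C(\gamma+|\tau|)$ and $v\le C\gamma$. These bounds give \eqref{ward}.

Since $\im m_n<0$, we have $\im\tau\le\frac{d-2}d|\im s|$. By Lemma \ref{wfacts}, $\tau\in\mathbb K$ and $\im(\alpha-\zeta)\ge c\gamma$ on $\mathbb K$. Combining this with $|\alpha-\zeta|\ge|\zeta|-C\gamma$ gives the remaining bound.
\end{proof}

\begin{lem}\label{regular}
Fix a pairing and half-edges $a,b$, and regard $X=X(a,b)$ as a function of $z$.

(a) If $K\ge1$ and $X(u+iKv)\le C$, then $X(u+iv)\le CK$.

(b) If $0<h\le1/400$ and $X(u+iv(1+jh))\le\xi\le1$ for $1\le j\le100$, then
\[
X(u+iv)\le2^{100}\xi+Ch^{100}.
\]
\end{lem}

\begin{proof}
Suppose $X(z_1)\le C$, and let $i,j$ be endpoints of the two edges. By \eqref{RS} and the Ward identity, $|R_{ij}(z_1)|\le C$ and $\|\mathbf R(z_1)\mathbf e_j\|^2\le C/\im z_1$. The spectral theorem gives
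\[
\|\mathbf R(z)\mathbf e_i\|\le(1+|z-z_1|/\im z)\,\|\mathbf R(z_1)\mathbf e_i\|.
\]
By the resolvent identity and \eqref{SR},
\[
X(z)\le C+C\,\frac{|z-z_1|}{\im z_1}\Big(1+\frac{|z-z_1|}{\im z}\Big).
\]
This proves (a).

For (b), take $z_1=u+iv(1+h)$. The last bound shows that each relevant entry $g(t)$ of $\mathbf S(u+iv(1+t))$ is analytic and bounded on the disc $|t-h|\le1/2$. By Cauchy's formula, its hundredth derivative is bounded on $[0,1/4]$. Hence
\[
\Big|\sum_{j=0}^{100}(-1)^j\binom{100}jg(jh)\Big|\le Ch^{100},
\]
and the bound on $g(0)$ follows.
\end{proof}

\end{document}
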